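\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\eps{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Two-phase problems with different operators]{Optimal regularity in higher dimension \\ for two-phase problems with different operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For two-phase problems driven by two different elliptic operators with constant coefficients, Caffarelli, De Silva and Savin proved in the plane that solutions are Lipschitz continuous, that global Lipschitz solutions are one-dimensional, and that solutions of the associated Bellman equation are of class $C^{2,1}$. We show that all three statements fail in every dimension $N\ge4$, where there are equivariant homogeneous solutions of any degree in $(0,2)$. In dimension three, on the contrary, solutions with comparable phases are of class $C^{0,1/2}$ whatever the operators, and the exponent $1/2$ is optimal in this class. The proof of this fact rests on a sharp two-point estimate of Alt--Caffarelli--Friedman type.
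\end{abstract}

\maketitle

\section{Introduction}

Let $A$ and $B$ be symmetric positive definite $N\times N$ matrices, and write $L_A=\operatorname{div}(A\nabla\,\cdot\,)$. The two-phase problem
\begin{equation}\label{two phase}
L_Aw=0\quad\text{in }\{w>0\},\qquad L_Bw=0\quad\text{in }\{w<0\}
\end{equation}
describes two segregated densities $w^\pm=\max\{\pm w,0\}$ which diffuse in different ways. It is coupled with a transmission law on the interface, typically
\begin{equation}\label{law}
(A\nu\cdot\nu)^q\,|\nabla w^+|=(B\nu\cdot\nu)^q\,|\nabla w^-| ,
\end{equation}
where $\nu$ is the unit normal. The value $q=1/2$ gives the Euler--Lagrange condition for
\begin{equation}\label{energy}
J(w)=\int A\nabla w^+\cdot\nabla w^++B\nabla w^-\cdot\nabla w^- .
\end{equation}
The value $q=1$ corresponds to the equation
\begin{equation}\label{broken}
L_Aw^+=L_Bw^-\qquad\text{in the sense of distributions},
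\end{equation}
which is satisfied by $w=L_BV-L_AV$ whenever $V$ solves the Bellman equation
\begin{equation}\label{bellman}
\min\{L_AV,\,L_BV\}=0 .
\end{equation}

For $N=2$, Caffarelli, De Silva and Savin \cite{CDS} proved that solutions are Lipschitz continuous, classified the global Lipschitz solutions, and deduced that solutions of \eqref{bellman} are of class $C^{2,1}$. Whether these results hold in higher dimension for the laws \eqref{law} has, to our knowledge, remained open. In this paper we show that they fail for every $N\ge4$. We also determine, for every $N\ge3$, the best H\"older exponent that does not depend on $A$ and $B$ in the following class, which does not refer to a particular law.

\begin{definition}\label{def: balanced}
A continuous solution $w$ of \eqref{two phase} in an open set $D$ is \emph{balanced}, with constant $\Lambda$, if
\[
\sup_{B_r(x_0)}w^+\le\Lambda\sup_{B_{2r}(x_0)}w^-\qquad\text{and}\qquad\sup_{B_r(x_0)}w^-\le\Lambda\sup_{B_{2r}(x_0)}w^+
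\]
whenever $w(x_0)=0$ and $B_{2r}(x_0)\Subset D$.
\end{definition}

Weak solutions of \eqref{broken} and local minimizers of \eqref{energy} are balanced, see Lemma \ref{lem: harnack}. In our first result, points of $\R^{2m}=\R^m\times\R^m$ are denoted by $(X,Y)$.

\begin{theorem}\label{thm: four}
Let $m\ge2$, $\eps\in(0,1)$, and
\[
L_A=\Delta_X+\eps^2\Delta_Y,\qquad L_B=\eps^2\Delta_X+\Delta_Y .
\]
There is a balanced solution $w\in H^1_\loc(\R^{2m})$ of \eqref{two phase}, homogeneous of degree $\gamma(m,\eps)$, with the following properties:
\begin{itemize}
\item $w$ depends only on $|X|$ and $|Y|$, $w(Y,X)=-w(X,Y)$, and $\{w>0\}=\{|X|>|Y|\}$;
\item $w$ is of class $C^1$ away from the origin, satisfies \eqref{law} there for every $q\in\R$, and solves \eqref{broken} in $\R^{2m}$.
\end{itemize}
The map $\eps\mapsto\gamma(m,\eps)$ is a bijection of $(0,1)$ onto $(0,2)$. Moreover $\gamma(m,\eps)\le Ce^{-cm}$, with $C,c>0$ depending only on $\eps$.
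\end{theorem}

Taking $m=2$ and adding variables on which $w$ does not depend, we obtain examples in every dimension $N\ge4$. For $\gamma<1$ they are not Lipschitz continuous, and no H\"older exponent serves for all pairs $A,B$. For $\gamma=1$ they are global Lipschitz solutions which are not one-dimensional. In high dimension the exponent is exponentially small even for operators that are very close to the Laplacian.

The three-dimensional case is different.

\begin{theorem}\label{thm: three}
Let $N=3$.
\begin{itemize}
\item[($i$)] For every $A$ and $B$ there is $\alpha=\alpha(A,B)>1/2$ such that any balanced solution $w\in C(\overline{B_1})$ of \eqref{two phase} satisfies
\[
\|w\|_{C^{0,\alpha}(B_{1/2})}\le C(A,B,\Lambda)\,\|w\|_{L^\infty(B_1)} .
\]
\item[($ii$)] For every $\alpha>1/2$ there are $A$, $B$ and a balanced solution of \eqref{two phase} in $\R^3$ which does not belong to $C^{0,\alpha}(B_{1/2})$.
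\end{itemize}
\end{theorem}

Part ($i$) follows from the next estimate, which replaces the Alt--Caffarelli--Friedman formula \cite{ACF}. It involves no transmission condition.

\begin{proposition}\label{prop: acf}
Let $N=3$. There are $\theta\in(1,2)$ and $C>0$, depending only on $A$ and $B$, with the following property. Let $u,v\in C(\overline{B_1})$ be nonnegative, with $uv\equiv0$. Assume that $u$ is $C^2$ with $L_Au\ge0$ in $B_1\cap\{u>0\}$, and that $v$ is $C^2$ with $L_Bv\ge0$ in $B_1\cap\{v>0\}$. Then
\[
u(x)\,v(y)\le C\,\frac{\|u\|_{\infty}\|v\|_{\infty}}{(1-|x|^2)^2(1-|y|^2)^2}\,|x-y|^{\theta}\qquad\forall x,y\in B_1 .
\]
\end{proposition}

The point is that $\theta>1$ however different the operators are. The examples in Section \ref{sec: construction} show that $1$ cannot be replaced by a larger number, and that no positive exponent works for all $A,B$ when $N\ge4$.

We now review the known results. For $A=B$, the Lipschitz bound is a classical consequence of \cite{ACF}. For two phases governed by the same fully nonlinear operator, see \cite{DS}. Equation \eqref{bellman} goes back to Brezis and Evans \cite{BE}, and its free boundary is studied in \cite{AM}. For $A\neq B$ and $N\ge3$, the H\"older exponents previously available depend on the matrices. They come from the De Giorgi--Nash--Moser and Evans--Krylov theorems, or from the anisotropic monotonicity formula of Soave and Terracini \cite{ST}. The classification of global Lipschitz solutions of anisotropic two-phase problems is still recorded as open, apart from the planar elliptic case, in \cite{CMST}. It was observed in \cite{CDS} and \cite{ST} that in $\R^3$ two different operators admit disjointly supported homogeneous solutions of degree less than one. Those pairs are not shown to satisfy \eqref{law}. Theorem \ref{thm: three}-($ii$) is a quantitative version of that observation.

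Our constructions use the main idea of Soave and Zilio \cite{SZ}. They build entire solutions of $\Delta V_i=V_i\sum_{j\ne i}V_j^2$ by imposing a group of isometries which permutes the components. All the components then grow at the same rate, and the rate is read off an eigenvalue problem for equivariant partitions of the sphere. Here we let the group exchange the \emph{operators} together with the phases. If every point of the interface is fixed by such an exchange, the transmission law comes for free. The cone $\{|X|=|Y|\}$ is familiar from the saddle solutions of the Allen--Cahn equation \cite{CT}. The proof of Proposition \ref{prop: acf} uses the doubling of variables of Ishii and Lions \cite{IL}, the analytic counterpart of the coupling of diffusions \cite{LR}. Its new ingredient is the norm \eqref{norm}, built from both matrices.

We state two consequences.

\begin{corollary}\label{cor: bellman}
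If $N=3$, every viscosity solution of \eqref{bellman} is locally of class $C^{2,\alpha}$ for some $\alpha=\alpha(A,B)>1/2$. If $N\ge4$, for every $\gamma\in(0,1)$ there are $A$, $B$ and a solution $V\in C^{2,\gamma}_\loc(\R^N)$ of \eqref{bellman} which is not in $C^{2,\alpha}(B_1)$ for any $\alpha>\gamma$.
\end{corollary}

\begin{corollary}\label{cor: competition}
For every $\alpha\in(0,1]$ there are $A$, $B$ and positive solutions $(u_\beta,v_\beta)$, $\beta>0$, of
\begin{equation}\label{system}
L_Au=\beta uv^2,\qquad L_Bv=\beta u^2v\qquad\text{in }B_1\subset\R^4
\end{equation}
which, as $\beta\to+\infty$, are bounded in $L^\infty(B_1)$ and unbounded in $C^{0,\alpha}(B_{1/2})$.
\end{corollary}

Hence the uniform bounds known for $A=B$ \cite{NTTV,SZ2} do not extend to \eqref{system}, and the dependence on the matrices of the exponent in \cite{ST} cannot be removed.

Two questions are not answered here. The examples of Theorem \ref{thm: three}-($ii$) are not claimed to satisfy \eqref{law}, so for \eqref{broken} and \eqref{bellman} in $\R^3$ we do not decide whether the exponent can be raised to $1$. Also, we do not claim that the solutions of Theorem \ref{thm: four} minimize \eqref{energy} among non-symmetric competitors.

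\medskip

\textbf{Structure of the paper:} Section \ref{sec: prel} collects some standard facts and derives the two corollaries from the theorems. Section \ref{sec: acf} contains the proofs of Proposition \ref{prop: acf} and Theorem \ref{thm: three}-($i$). The equivariant solutions of Theorems \ref{thm: four} and \ref{thm: three}-($ii$) are constructed in Section \ref{sec: construction}.

\section{Preliminaries and applications of the main theorems}\label{sec: prel}

Let $\Omega\subset\R^N$ be an open connected cone, with boundary nonempty and smooth away from the origin. Let $\lambda_1$ be the first Dirichlet eigenvalue of $(A^{-1/2}\Omega)\cap\S^{N-1}$, and define $\gamma_A(\Omega)>0$ by
\begin{equation}\label{exponent}
\gamma_A(\Omega)\big(\gamma_A(\Omega)+N-2\big)=\lambda_1 .
\end{equation}
Up to a constant factor, there is a unique positive homogeneous solution $\psi$ of $L_A\psi=0$ in $\Omega$ vanishing on $\pa\Omega$, and its degree is $\gamma=\gamma_A(\Omega)$. It is smooth up to $\pa\Omega\setminus\{0\}$, and Hopf's lemma gives
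\begin{equation}\label{hopf}
C^{-1}|x|^{\gamma-1}\dist(x,\pa\Omega)\le\psi(x)\le C|x|^{\gamma-1}\dist(x,\pa\Omega)\qquad\text{in }\Omega .
\end{equation}

\begin{lemma}\label{lem: harnack}
Solutions of \eqref{broken} in $H^1_\loc$ and local minimizers of \eqref{energy} are balanced solutions of \eqref{two phase}, with $\Lambda$ depending only on $A$ and $B$.
\end{lemma}

\begin{proof}
In the first case $w$ solves $\operatorname{div}(a(x)\nabla w)=0$, where $a=A$ in $\{w>0\}$ and $a=B$ elsewhere. In the second case $w$ is a quasi-minimum of the Dirichlet integral. Both properties are preserved when we change the sign of $w$ or add a constant. Both imply continuity and, for functions that are nonnegative in $B_{2r}(x_0)$, the Harnack inequality $\sup_{B_r(x_0)}\le C\inf_{B_r(x_0)}$; see \cite[Chapter 8]{GT} and \cite{DT}. In particular \eqref{two phase} holds. If $w(x_0)=0$, we apply the Harnack inequality to $w+\sup_{B_{2r}(x_0)}w^-$ and to $\sup_{B_{2r}(x_0)}w^+-w$.
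\end{proof}

\subsection{The Bellman equation}

\begin{proof}[Proof of Corollary \ref{cor: bellman}]
Let $N=3$. By the Evans--Krylov theorem, viscosity solutions of concave uniformly elliptic equations are $C^2$ \cite[Chapter 6]{CC}. The function $w=L_BV-L_AV$ is therefore continuous, and \eqref{bellman} says that
\begin{equation}\label{V and w}
L_BV=w^+,\qquad L_AV=w^- .
\end{equation}
Since the operators commute, \eqref{broken} holds, and so does \eqref{two phase}. The continuous functions $w^\pm$ are then nonnegative subsolutions, hence belong to $H^1_\loc$. By Lemma \ref{lem: harnack} and Theorem \ref{thm: three}-($i$) we have $w\in C^{0,\alpha}_\loc$, and Schauder estimates give $V\in C^{2,\alpha}_\loc$.

For the second statement it suffices to consider $N=4$. Let $w$ be given by Theorem \ref{thm: four}, with degree $\gamma\in(0,1)$. We look for a solution of $L_BV=w^+$ which is homogeneous of degree $2+\gamma$. After a linear change of variables, this amounts to an equation
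\[
\Delta_{\S^3}\,g+(2+\gamma)(4+\gamma)\,g=f
\]
with $f$ Lipschitz continuous. It is solvable because $2+\gamma$ is not an integer, and we obtain $V\in C^{2,\gamma}_\loc(\R^4)$.

The function $h=L_AV-w^-$ satisfies $L_Bh=L_Aw^+-L_Bw^-=0$ in $\R^4$. Thus $h$ is smooth and homogeneous of non-integer degree, so $h=0$. This proves \eqref{V and w}, and hence \eqref{bellman}. Finally, $L_BV=w^+$ is not in $C^{0,\alpha}(B_1)$ if $\alpha>\gamma$.
\end{proof}

\subsection{Strongly competing systems}

\begin{proof}[Proof of Corollary \ref{cor: competition}]
Let $w$ be given by Theorem \ref{thm: four} with $m=2$ and degree $\gamma<\alpha$, and let $\Omega=\{w>0\}$. As in \cite{SZ}, we minimize
\[
\mathcal E_\beta(u,v)=\int_{B_1}A\nabla u\cdot\nabla u+B\nabla v\cdot\nabla v+\beta u^2v^2
\]
among equivariant pairs. Here this means that $u$ and $v$ depend only on $|X|$ and $|Y|$, and $v(X,Y)=u(Y,X)$. The boundary datum is $(w^+,w^-)$.

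A nonnegative minimizer $(u_\beta,v_\beta)$ exists by the direct method. The functional is invariant under the symmetries involved, so the minimizer solves \eqref{system} by the principle of symmetric criticality \cite{Pa}. By the maximum principle $0<u_\beta,v_\beta\le\max_{\pa B_1}w$ in $B_1$.

Since $\mathcal E_\beta(u_\beta,v_\beta)\le\mathcal E_0(w^+,w^-)$, any weak limit $(u,v)$ as $\beta\to+\infty$ is equivariant and satisfies
\[
uv=0,\qquad \int_{B_1}A\nabla u\cdot\nabla u\le\int_{B_1}A\nabla w^+\cdot\nabla w^+ .
\]
By equivariance the traces of $u$ and $v$ on $\{|X|=|Y|\}$ coincide, so $u=(u-v)^+$ has zero trace there. Hence $u-w^+\in H^1_0(\Omega\cap B_1)$, and the Dirichlet principle forces $u=w^+$ in $\Omega\cap B_1$. As $w^+\notin C^{0,\alpha}(B_{1/2}\cap\Omega)$, no sequence $u_{\beta_n}$ with $\beta_n\to+\infty$ is bounded in $C^{0,\alpha}(B_{1/2})$.
\end{proof}

\section{An Alt--Caffarelli--Friedman type estimate in dimension three}\label{sec: acf}

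Throughout this section $N=3$. Unless otherwise stated, $c_0$ and $C$ denote positive constants depending only on $A$ and $B$.

An \emph{$A$-frame} is a triple of vectors with $\sum_k\xi_k\otimes\xi_k=A$, that is, the image under $A^{1/2}$ of an orthonormal basis. For any such frame and any symmetric matrix $S$,
\[
\sum_kS(\xi_k,\xi_k)=\tr(AS).
\]
By the singular value decomposition, any bilinear form is represented by a nonnegative diagonal matrix in a suitable pair consisting of an $A$-frame and a $B$-frame. The diagonal entries are the singular values of its matrix in any other such pair.

We introduce the norm
\begin{equation}\label{norm}
\Phi(z):=\max\Big\{\det\big(z,A^{1/2}e,B^{1/2}f\big):\ |e|=|f|=1\Big\}.
\end{equation}
It is the largest singular value of the bilinear form $\det(z,\cdot,\cdot)$. In general it is not smooth on $\R^3\setminus\{0\}$, and we denote by $\pa\Phi(z)$ its subdifferential. The next lemma is the core of the argument.

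\begin{lemma}\label{lem: coupling}
Let $z\neq0$ and $p\in\pa\Phi(z)$. There are $\lambda\in[C^{-1},C]$, a $\lambda A$-frame $(\tilde\xi_k)$ and a $\lambda^{-1}B$-frame $(\tilde\zeta_k)$ with the following properties. The functions
\[
\phi_k(r):=\Phi\big(z+r(\tilde\xi_k-\tilde\zeta_k)\big)
\]
are smooth near $r=0$, with $\phi_k'(0)=p\cdot(\tilde\xi_k-\tilde\zeta_k)$, and
\begin{equation}\label{coupling}
\sum_{k=1}^3\Big(\Phi(z)\,\phi_k''(0)+2\,(p\cdot\tilde\xi_k)(p\cdot\tilde\zeta_k)\Big)\le-c_0 .
\end{equation}
\end{lemma}

\begin{proof}
By homogeneity we may assume that $\Phi(z)=1$.

\smallskip
\noindent\textbf{Adapted coordinates.} The form $\det(z,\cdot,\cdot)$ has rank two and kernel $\R z$. Hence there are an $A$-frame $(\xi_i)$ and a $B$-frame $(\zeta_j)$ such that
\[
\big(\det(z,\xi_i,\zeta_j)\big)_{ij}=\diag(1,\sigma,0),\qquad0<\sigma\le1 ,
\]
and $\xi_3$, $\zeta_3$ are parallel to $z$. We use coordinates $h=(h_1,h_2,h_3)$ with respect to the basis $(\xi_1,\zeta_1,z)$. This basis consists of bounded vectors and has determinant one, so the change of coordinates and its inverse are bounded by $C$. After changing some signs, we have
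\begin{align*}
\xi_1&=(1,0,0),&\xi_2&=(0,s,a),&\xi_3&=(0,0,c),\\
\zeta_1&=(0,1,0),&\zeta_2&=(-t,0,b),&\zeta_3&=(0,0,d),
\end{align*}
where $a,b\in\R$, $0<s,t\le C$, $st=\sigma$, and $c,d\ge C^{-1}$.

\smallskip
\noindent\textbf{The case $\sigma<1$.} The largest singular value is simple, so $\Phi$ is smooth near $z$. Set $\kappa=(1-\sigma^2)^{-1}$. For a small matrix $E$, the largest singular value of $Z=\diag(1,\sigma,0)+E$ is
\[
1+E_{11}+\frac\kappa2\big(E_{12}^2+E_{21}^2+2\sigma E_{12}E_{21}\big)+\frac12\big(E_{13}^2+E_{31}^2\big)+O(|E|^3).
\]
This is the usual second order perturbation formula, applied to the top eigenvalue of the symmetric matrix $\left(\begin{smallmatrix}0&Z\\Z^T&0\end{smallmatrix}\right)$. To expand $\Phi(z+h)$ we take $E_{ij}=\det(h,\xi_i,\zeta_j)$, so that
\[
E_{11}=h_3,\quad E_{12}=-bh_2,\quad E_{21}=-ah_1,\quad E_{13}=-dh_2,\quad E_{31}=-ch_1 .
\]
Thus $p\cdot h=h_3$, and the only nonzero entries of $S=D^2\Phi(z)$ are
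\[
S_{11}=\kappa a^2+c^2,\qquad S_{22}=\kappa b^2+d^2,\qquad S_{12}=S_{21}=\kappa\sigma ab .
\]

Let $M=S-p\otimes p$. Its matrix in the two frames is
\[
T:=\big(M(\xi_i,\zeta_j)\big)_{ij}=\begin{pmatrix}\kappa\sigma ab&-tS_{11}&0\\ sS_{22}&-\kappa ab&-ad\\0&-bc&-cd\end{pmatrix}.
\]
Let $\tau_1\ge\tau_2\ge\tau_3$ be the singular values of $T$, and $\tau=\tau_1+\tau_2+\tau_3$. Since $S(h,h)\ge c^2h_1^2+d^2h_2^2$, we have $|M^{-1}|\le C$, and therefore $\tau_3\ge C^{-1}$.

We compare $\tau^2$ with
\[
\Pi:=\tr(AS)\tr(BS)=(S_{11}+s^2S_{22})(t^2S_{11}+S_{22}).
\]
Put $Q=a^2d^2+b^2c^2$, so that $S_{11}S_{22}=\kappa^2a^2b^2+\kappa Q+c^2d^2$. Then
\begin{align*}
\Pi&=t^2S_{11}^2+s^2S_{22}^2+(1+\sigma^2)\big(\kappa^2a^2b^2+\kappa Q+c^2d^2\big),\\
\sum_{i,j}T_{ij}^2&=t^2S_{11}^2+s^2S_{22}^2+(1+\sigma^2)\kappa^2a^2b^2+Q+c^2d^2,\\
T_{11}T_{22}-T_{12}T_{21}&=\sigma\big(\kappa Q+c^2d^2\big).
\end{align*}
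Now $(1+\sigma^2)\kappa-1=2\sigma^2\kappa$, and every $2\times2$ minor of $T$ is bounded by $\tau_1\tau_2$. Hence
\[
\Pi-\sum_i\tau_i^2=\sigma^2\big(2\kappa Q+c^2d^2\big)\le2\sigma\big(\kappa Q+c^2d^2\big)\le2\tau_1\tau_2 .
\]
It follows that $\tau^2\ge\Pi+2\tau_3(\tau_1+\tau_2)\ge\Pi+\frac43\tau_3\tau$, and so
\begin{equation}\label{gap}
\tau-\sqrt\Pi\ge\tfrac23\tau_3 .
\end{equation}

Let $\lambda=(\tr(BS)/\tr(AS))^{1/2}$. It lies in $[C^{-1},C]$ because $S\ge0$ and $S\ne0$. Choose an $A$-frame and a $B$-frame in which $M$ is represented by $\diag(\tau_1,\tau_2,\tau_3)$, and multiply them by $\lambda^{1/2}$ and $\lambda^{-1/2}$ respectively. With this choice the left hand side of \eqref{coupling} equals
\[
\lambda\tr(AS)+\lambda^{-1}\tr(BS)-2\sum_kM(\tilde\xi_k,\tilde\zeta_k)=2\sqrt\Pi-2\tau ,
\]
and \eqref{coupling} follows from \eqref{gap}.

\smallskip
\noindent\textbf{The case $\sigma=1$.} Now $st=1$, so $\lambda:=t\in[C^{-1},C]$. We take
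\[
(\tilde\xi_1,\tilde\xi_2,\tilde\xi_3)=t^{1/2}(\xi_1,\xi_2,\xi_3),\qquad(\tilde\zeta_1,\tilde\zeta_2,\tilde\zeta_3)=t^{-1/2}(-\zeta_2,\zeta_1,-\zeta_3).
\]
Each difference $\tilde\xi_k-\tilde\zeta_k$ is parallel to $z$, and $p\cdot z=1$. Hence $\phi_k$ is affine near $0$, with the required slope.

Write $p\cdot h=p_1h_1+p_2h_2+h_3$. The left hand side of \eqref{coupling} is $2D(p)-2cd$, where
\[
D(p):=(p\cdot\xi_2)(p\cdot\zeta_1)-(p\cdot\xi_1)(p\cdot\zeta_2)=sp_2^2+ap_2+tp_1^2-bp_1 .
\]
This is a convex function of $(p_1,p_2)$. The set $\pa\Phi(z)$ is the convex hull of the linear forms $\det(\cdot,\xi,\zeta)$ which realize the maximum in \eqref{norm}, namely those with
\[
\xi=\omega_1\xi_1+\omega_2\xi_2,\qquad\zeta=\omega_1\zeta_1+\omega_2\zeta_2,\qquad\omega_1^2+\omega_2^2=1 .
\]
Such a form $p$ vanishes on $\xi$ and on $\zeta$. Thus the vectors $(p\cdot\xi_1,p\cdot\xi_2)$ and $(p\cdot\zeta_1,p\cdot\zeta_2)$ are both orthogonal to $(\omega_1,\omega_2)$, and $D(p)=0$. By convexity $D\le0$ on $\pa\Phi(z)$. Since $cd\ge C^{-2}$, this gives \eqref{coupling}.
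\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: acf}]
We may assume that $u,v\le1$. Let $\theta\in(1,2)$ be a number to be chosen, let $\eta(x)=1-|x|^2$, and fix $\delta>0$. The compact sets $\{u\ge\delta\}$ and $\{v\ge\delta\}$ are disjoint. If they are nonempty, the maximum
\[
K:=\max_{u(x)\ge\delta,\ v(y)\ge\delta}\frac{\eta(x)^2\eta(y)^2\,(u(x)-\delta)(v(y)-\delta)}{\Phi(x-y)^\theta}
\]
is therefore attained at some pair $(x,y)$. It suffices to bound $K$ independently of $\delta$, and we may suppose that $K>1$.

Set $z=x-y$, $\rho=\Phi(z)$ and $\mu=K^{-1/\theta}<1$. Since $K\rho^\theta\le\eta(x)^2\eta(y)^2$ and $\theta<2$, we have
\begin{equation}\label{close}
\rho\le\mu\min\{\eta(x),\eta(y)\}.
\end{equation}
The functions $F=\log(u-\delta)+2\log\eta$ and $G=\log(v-\delta)+2\log\eta$ are $C^2$ near $x$ and $y$ respectively. For $(x',y')$ near $(x,y)$,
\begin{equation}\label{touch}
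F(x')+G(y')\le\theta\log\Phi(x'-y')+\log K ,
\end{equation}
with equality at $(x,y)$.

\smallskip
\noindent\textbf{First order conditions.} Translating both points by the same vector, we find $\nabla F(x)=-\nabla G(y)$. Keeping $y$ fixed, we see that a differentiable function touches the convex function $\Phi$ from below at $z$. Hence
\[
\nabla F(x)=-\nabla G(y)=\theta p/\rho\qquad\text{for some }p\in\pa\Phi(z),
\]
and in particular $|p|\le C$. Let $\lambda$, $\tilde\xi_k$, $\tilde\zeta_k$ be given by Lemma \ref{lem: coupling}, and set
\[
P:=\lambda Ap\cdot p+\lambda^{-1}Bp\cdot p\le C .
\]

\smallskip
\noindent\textbf{Second order conditions.} We restrict \eqref{touch} to the lines $(x+r\tilde\xi_k,y+r\tilde\zeta_k)$, differentiate twice at $r=0$, and sum over $k$. Using
\[
\sum_k\phi_k'(0)^2=P-2\sum_k(p\cdot\tilde\xi_k)(p\cdot\tilde\zeta_k)
\]
and \eqref{coupling}, we obtain
\begin{equation}\label{upper}
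\lambda L_AF(x)+\lambda^{-1}L_BG(y)\le\frac\theta{\rho^2}\sum_k\big(\rho\,\phi_k''(0)-\phi_k'(0)^2\big)\le-\frac\theta{\rho^2}\,(c_0+P).
\end{equation}

On the other hand, $L_Au\ge0$ gives $L_Af\ge-A\nabla f\cdot\nabla f$ for $f=\log(u-\delta)$, and similarly for $v$. By \eqref{close}, at both $x$ and $y$ we have $|\nabla\log\eta|\le C\mu/\rho$ and $|D^2\log\eta|\le C\mu/\rho^2$. Therefore
\begin{equation}\label{lower}
\lambda L_AF(x)+\lambda^{-1}L_BG(y)\ge-\frac{\theta^2P+C\mu}{\rho^2}.
\end{equation}
From \eqref{upper} and \eqref{lower} we get $c_0\le(\theta-1)P+C\mu$. Since $P\le C$, we can fix $\theta>1$, depending only on $A$ and $B$, so that $(\theta-1)P\le c_0/2$. Then $\mu\ge c_0/(2C)$, which is the desired bound on $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: three}-($i$)]
Assume that $|w|\le1$, and let $\alpha=\theta/2>1/2$. In this proof $C$ may also depend on $\Lambda$. Let $x_0\in B_{3/4}$ with $w(x_0)=0$, let $r\le1/16$, and put $M_\pm(r)=\sup_{B_r(x_0)}w^\pm$. Definition \ref{def: balanced} and Proposition \ref{prop: acf}, applied to $(w^+,w^-)$, give
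\[
M_\pm(r)^2\le\Lambda\,M_\pm(r)\,M_\mp(2r)\le Cr^{2\alpha}.
\]
Hence $|w|\le C\varrho^{\alpha}$ in $B_{5/8}$, where $\varrho(x)=\min\{\dist(x,\{w=0\}),1/16\}$.

In $B_{\varrho(x)}(x)$ the function $w$ solves one of the two equations in \eqref{two phase}. Interior estimates then give $|\nabla w|\le C\varrho^{\alpha-1}$ in $B_{9/16}\setminus\{w=0\}$. Now let $x,y\in B_{1/2}$. If $|x-y|<\varrho(x)/2$, we integrate the gradient bound along the segment joining them. Otherwise $\varrho(x),\varrho(y)\le3|x-y|$, and we use the bound on $|w|$. In both cases $|w(x)-w(y)|\le C|x-y|^\alpha$.
\end{proof}

\section{Construction of equivariant solutions}\label{sec: construction}

The following notion is modelled on the admissible triplets of \cite{SZ}.

\begin{definition}\label{def: admissible}
Let $\Omega$ be a cone as in Section \ref{sec: prel}. An \emph{exchange} for $(A,B,\Omega)$ is an orthogonal matrix $R$ such that
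\[
RAR^T=B\qquad\text{and}\qquad R\Omega=\R^N\setminus\overline\Omega .
\]
The triplet $(A,B,\Omega)$ is \emph{admissible} if it has an exchange.
\end{definition}

\begin{lemma}\label{lem: equivariant}
Let $(A,B,\Omega)$ be admissible, let $R$ be an exchange, and extend the function $\psi$ of Section \ref{sec: prel} by zero outside $\Omega$. Set
\[
w:=\psi-\psi\circ R^{-1}.
\]
\begin{itemize}
\item[($i$)] The function $w$ does not depend on the choice of $R$. It is a balanced solution of \eqref{two phase} in $\R^N$, homogeneous of degree $\gamma_A(\Omega)$.
\item[($ii$)] If a point $x\in\pa\Omega\setminus\{0\}$ is fixed by some exchange, then at $x$
\[
|\nabla w^+|=|\nabla w^-|\qquad\text{and}\qquad A\nu\cdot\nu=B\nu\cdot\nu .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $O$ be an orthogonal matrix which preserves $A$ and $\Omega$. By uniqueness $\psi\circ O$ is a positive multiple of $\psi$. The two functions have the same norm in $L^2(B_1)$, so $\psi\circ O=\psi$. Taking $O=R^{-1}R'$, where $R'$ is another exchange, we see that $w$ does not depend on $R$.

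Since $R^TBR=A$, we have $L_B(\psi\circ R^{-1})=0$ in $R\Omega$, so \eqref{two phase} holds. Let $x_0\in\pa\Omega$ and $r>0$. The cone is smooth away from the origin, so on each side of $\pa\Omega$ the ball $B_r(x_0)$ contains a point at distance at least $r/C$ from $\pa\Omega$. By \eqref{hopf}, both $\sup_{B_r(x_0)}w^+$ and $\sup_{B_r(x_0)}w^-$ are then comparable to $r(r+|x_0|)^{\gamma-1}$, uniformly in $x_0$ and $r$. Thus $w$ is balanced.

If $Rx=x$, the identity $w^-=\psi\circ R^{-1}$ gives $|\nabla w^-(x)|=|\nabla w^+(x)|$. Moreover $R$ swaps the two sides of $\pa\Omega$, so $R\nu=-\nu$. Hence $B\nu\cdot\nu=AR^T\nu\cdot R^T\nu=A\nu\cdot\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: four}]
Let $\Omega=\{|X|>|Y|\}$. For every $O\in\mathcal O(m)$ the map
\[
R_O(X,Y)=(O^{-1}Y,\,OX)
\]
is an exchange, and we let $w$ be the function given by Lemma \ref{lem: equivariant}. The group $\mathcal O(m)\times\mathcal O(m)$ preserves $A$ and $\Omega$, so $w$ depends only on $|X|$ and $|Y|$. Taking for $O$ the identity, we get $w(Y,X)=-w(X,Y)$.

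If $|X|=|Y|$, there is $O$ with $OX=Y$, and $R_O$ fixes $(X,Y)$. So Lemma \ref{lem: equivariant}-($ii$) applies at every point of $\pa\Omega\setminus\{0\}$. Consequently $w$ is $C^1$ away from the origin and satisfies \eqref{law} for every $q$. The case $q=1$ says that the conormal derivatives of the two phases match, whence \eqref{broken} holds in $\R^{2m}\setminus\{0\}$. Since $|\nabla w|\le C|x|^{\gamma-1}$, we have $w\in H^1_\loc(\R^{2m})$, and the flux through $\pa B_r$ is $O(r^{\gamma+2m-2})$. Hence \eqref{broken} also holds across the origin.

It remains to study $\gamma(m,\eps)=\gamma_A(\Omega)$. On $\S^{2m-1}$ we write $|X|=\cos\vartheta$ and $|Y|=\sin\vartheta$. Then
\[
(A^{-1/2}\Omega)\cap\S^{2m-1}=\{\vartheta<\vartheta_\eps\},\qquad\vartheta_\eps=\arctan(1/\eps)\in(\pi/4,\pi/2).
\]
The first eigenvalue $\lambda_1$ of this domain is a continuous and strictly decreasing function of $\vartheta_\eps$.

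For $\vartheta_\eps=\pi/4$ the first eigenfunction is $|X|^2-|Y|^2$, so $\gamma\to2$ as $\eps\to1$. As $\eps\to0$, the complement of the domain shrinks to the sphere $\{X=0\}$. This has codimension $m\ge2$, hence zero capacity, so $\lambda_1\to0$ and $\gamma\to0$. Therefore $\gamma(m,\cdot)$ is a bijection of $(0,1)$ onto $(0,2)$.

Finally, fix $\eps$ and $\vartheta_1\in(\pi/4,\vartheta_\eps)$. The surface measure is a multiple of $(\sin2\vartheta)^{m-1}d\vartheta$. Take the test function which equals $1$ for $\vartheta\le\vartheta_1$ and decreases linearly to $0$ at $\vartheta_\eps$. Since $\int_0^{\pi/4}(\sin2\vartheta)^{m-1}d\vartheta\ge1/(2m)$, we find
\[
\lambda_1\le Cm\,(\sin2\vartheta_1)^{m-1}.
\]
By \eqref{exponent} we have $\gamma\le\lambda_1/(2m-2)$, and the exponential bound follows.
\end{proof}

\begin{remark}
For $m=2$ the solution is explicit. In $\{|X|>|Y|\}$,
\[
w=\big(\eps^2|X|^2+|Y|^2\big)^{\gamma/2}\,P_{\gamma/2}\!\left(\frac{\eps^2|X|^2-|Y|^2}{\eps^2|X|^2+|Y|^2}\right),
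\]
where $P_{\gamma/2}$ is the Legendre function and $(\eps^2-1)/(\eps^2+1)$ is its zero in $(-1,0)$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm: three}-($ii$)]
For $\delta,\eps\in(0,1)$ let
\[
\Omega=\big\{\delta x_1|x|+x_2^2-x_3^2>0\big\},\qquad A=\diag(1,1,\eps^2),\qquad B=\diag(1,\eps^2,1).
\]
The trace of $\Omega$ on $\S^2$ is $\{f>0\}$, where $f=\delta x_1+x_2^2-x_3^2$.

We first check that $\Omega$ is a cone as in Section \ref{sec: prel}. Suppose that $f(x)=0$ and $\nabla f(x)=\mu x$ at some $x\in\S^2$. Then $\mu=x\cdot\nabla f=-\delta x_1$, and the first component of $\nabla f=\mu x$ gives $\delta=-\delta x_1^2$, which is impossible. So $\pa\Omega$ is smooth away from the origin. The set $W=\Omega\cap\{x_3=0\}$ is a planar sector, whose opening $\omega_\delta$ tends to $2\pi$ as $\delta\to0$. Rotating a point about the $x_1$-axis towards the plane $\{x_3=0\}$ does not decrease $f$, so $\Omega$ is connected.

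The map $(x_1,x_2,x_3)\mapsto(-x_1,x_3,x_2)$ is an exchange. Lemma \ref{lem: equivariant} therefore gives a balanced solution $w\not\equiv0$, homogeneous of degree $\gamma_A(\Omega)$.

For fixed $\delta$, every compact subset of the wedge $W\times\R$ is contained in
\[
A^{-1/2}\Omega=\{x:(x_1,x_2,\eps x_3)\in\Omega\}
\]
when $\eps$ is small. The wedge cuts on $\S^2$ a lune with first eigenvalue $\frac\pi{\omega_\delta}\big(\frac\pi{\omega_\delta}+1\big)$. By the variational characterization of the first eigenvalue,
\[
\limsup_{\eps\to0}\gamma_A(\Omega)\le\pi/\omega_\delta .
\]
Given $\alpha>1/2$, we choose first $\delta$ and then $\eps$ so that $\gamma_A(\Omega)<\alpha$. Then $w\notin C^{0,\alpha}(B_{1/2})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF} H. W. Alt, L. A. Caffarelli and A. Friedman, \emph{Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc. 282 (1984).

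\bibitem{AM} J. Andersson and H. Mikayelyan, \emph{The zero level set for a certain weak solution, with applications to the Bellman equations}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{BE} H. Brezis and L. C. Evans, \emph{A variational inequality approach to the Bellman--Dirichlet equation for two elliptic operators}, Arch. Rational Mech. Anal. 71 (1979).

\bibitem{CT} X. Cabr\'e and J. Terra, \emph{Saddle-shaped solutions of bistable diffusion equations in all of $\R^{2m}$}, J. Eur. Math. Soc. 11 (2009).

\bibitem{CC} L. A. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.

\bibitem{CDS} L. A. Caffarelli, D. De Silva and O. Savin, \emph{Two-phase anisotropic free boundary problems and applications to the Bellman equation in 2D}, Arch. Ration. Mech. Anal. 228 (2018).

\bibitem{CMST} E. Casey, C. Mihaila, M. Soria-Carro and C. Torres-Latorre, \emph{A fully nonlinear parabolic segregation problem}, arXiv:2610.38480.

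\bibitem{DS} D. De Silva and O. Savin, \emph{Lipschitz regularity of solutions to two-phase free boundary problems}, Int. Math. Res. Not. (2019).

\bibitem{DT} E. DiBenedetto and N. S. Trudinger, \emph{Harnack inequalities for quasi-minima of variational integrals}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990).

\bibitem{LR} T. Lindvall and L. C. G. Rogers, \emph{Coupling of multidimensional diffusions by reflection}, Ann. Probab. 14 (1986).

\bibitem{NTTV} B. Noris, H. Tavares, S. Terracini and G. Verzini, \emph{Uniform H\"older bounds for nonlinear Schr\"odinger systems with strong competition}, Comm. Pure Appl. Math. 63 (2010).

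\bibitem{Pa} R. S. Palais, \emph{The principle of symmetric criticality}, Comm. Math. Phys. 69 (1979).

\bibitem{ST} N. Soave and S. Terracini, \emph{An anisotropic monotonicity formula, with applications to some segregation problems}, J. Eur. Math. Soc. 25 (2023).

\bibitem{SZ2} N. Soave and A. Zilio, \emph{Uniform bounds for strongly competing systems: the optimal Lipschitz case}, Arch. Ration. Mech. Anal. 218 (2015).

\bibitem{SZ} N. Soave and A. Zilio, \emph{Multidimensional entire solutions for an elliptic system modelling phase separation}, Anal. PDE 9 (2016).

\end{thebibliography}

\end{document}
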